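\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Deterministic approximation of the volume radius\\ of high-dimensional polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that approximates the volume of an $n$-dimensional polytope within a factor $(1+\eps)^n$. The polytope may be given by $m$ inequalities, by $m$ vertices, or as a projection of a polytope with $m$ facets. For fixed $\eps$, the running time is polynomial when $m=O(n)$ and quasi-polynomial for every $m$. Earlier deterministic algorithms with this guarantee take time exponential in $n$, which is unavoidable for bodies given by an oracle. The same guarantee follows for the number of linear extensions of a poset and for partition functions of piecewise linear concave Hamiltonians. The proof regularises the uniform measure at a small cost in free entropy per variable, after which the free entropy is captured by a sum-of-squares program of low degree.

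\smallskip
\noindent\emph{Keywords:} volume computation, derandomisation, log-concave measures, sums of squares
\end{abstract}

\section{Introduction}

Estimating the volume of a convex body in $\R^n$ is one of the few tasks for which randomness provably helps. Given a membership oracle, the algorithm of Dyer, Frieze and Kannan \cite{DFK} reaches any relative accuracy in randomised polynomial time. A deterministic algorithm making polynomially many queries must instead lose a factor $(cn/\ln n)^{n/2}$ \cite{Elekes,BF87}. Even to find the \emph{volume radius} $\vol^{1/n}$ within a factor $1+\eps$, for small $\eps$, it needs $(1/\eps)^{\Omega(n)}$ queries \cite{BF88}. This last bound is matched by the algorithms of Dadush and Vempala \cite{DV} and Dadush \cite{Dadush}.

These lower bounds do not apply to a polytope whose inequalities are written down. Its exact volume is \#P-hard to compute \cite{DF}, and it is a long-standing problem to determine how well it can be approximated without randomness. For a polytope with $m$ facets, Barvinok and Rudelson \cite{BR} give an efficiently computable estimate that is correct within $C^{m-n}$, for an absolute constant $C$. For order polytopes, the entropy bounds of Kahn and Kim \cite{KK} give a factor $e^n$. Arbitrary relative accuracy is available for certain truncated graph polytopes, which are small perturbations of a cube \cite{GS,BeR,GN}. To our knowledge, no deterministic algorithm running in time $2^{o(n)}$ was known to approximate the volume radius within every fixed factor $1+\eps$, even for polytopes with $3n$ facets.

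We show that the exponential barrier for the volume radius disappears for all explicitly given polytopes. There is a polynomial-time approximation scheme when the description has $O(n)$ inequalities, and a quasi-polynomial one in general. No sparsity, symmetry or conditioning is assumed, and auxiliary variables are allowed. We do not obtain a factor $1+\eps$ for the volume itself; that question remains open.

The strategy has a parallel in the work of Barbier, Panchenko and S\'aenz \cite{BPS} on replica symmetry for log-concave Gibbs measures, which does not treat algorithms. They add a weak Gaussian regularisation and a further perturbation, both invisible in the free entropy per variable. These force the observables to concentrate, and log-concavity then allows the perturbation to be removed. Our proof has three loosely analogous steps. Our regularisation has the same form as theirs, although we use it through a transport inequality. Our perturbation is different: it averages over correlated replicas. An iterated form of the Gaussian Brascamp--Lieb inequality then shows that the square root of the slack of each constraint concentrates on polynomials of low degree. In the last step, log-concavity shows that sparse random violations of the constraints can be undone at a small cost.

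Several ideas are borrowed. Writing a Gaussian integral as a control problem is due to Bou\'e and Dupuis \cite{BD}, and the compatibility of this formula with convexity was exploited by Borell \cite{Borell}; see also \cite{Lehec}. Polynomial decision rules with sum-of-squares constraints are used in stochastic programming \cite{BK}. A different semidefinite hierarchy for volumes appears in \cite{HLS}. Approximating slack functions by simple non-negative functions is central to lower bounds for extended formulations \cite{CLRS,LRS,KMR}. Lemma~\ref{lem:jackson} below is a Gaussian dual form of the heat-smoothing estimates of Mendel and Naor \cite{MN} and Eskenazis and Ivanisvili \cite{EI}. In a related direction, Montanari and Ren \cite{MR} recently used log-concavity to show that certain Ising free energies are determined by local statistics of the graph. What is new here is that a degree depending only on $\eps$ and $m/n$ suffices for every polytope.

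\paragraph{Organisation of the paper.} Section~\ref{sec:setting} defines the convex program and states the results. Section~\ref{sec:intermediate} introduces the perturbation and the three propositions on which the results rest. Section~\ref{sec:background} collects the standard tools, and Section~\ref{sec:proofs} contains the proofs.

\section{Setting and main results}\label{sec:setting}

The input is an integer $n\ge1$ and a list of $m$ rational affine functions $s_i(z)=b_i-(a_i,z)$ on $\R^d$, with $d\ge n$. We call these functions \emph{slacks} and denote the total bit length by $L$. We assume that
\[
 Q:=\{z\in\R^d: s_i(z)\ge0\text{ for all }i\in[m]\}
\]
is non-empty and bounded, which forces $m>d$. The polytope of interest is $P:=\pi(Q)\subset\R^n$, where $\pi$ keeps the first $n$ coordinates. The case $d=n$ is the usual description by inequalities. The uniform measure on $P$ is a log-concave Gibbs measure, and its \emph{free entropy} is $\ln\vol P$.

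Let $B$ be the Euclidean unit ball of $\R^n$ and let $R:=4n^2$. We say that the input and an accuracy $\eps$ are in \emph{standard form} if $Q$ has non-empty interior, no $a_i$ is zero, $1/\eps$ is an integer, and
\[
 \eps\le 1/10\,,\qquad \eps n\ge1\,,\qquad B\subseteq P\subseteq RB\,.
\]
Section~\ref{sec:proofmain} reduces every instance to this form. We use throughout the parameters
\begin{equation}\label{eq:param}
 \theta:=\frac{\eps n}{m}\,,\qquad \eta:=\eps\theta^2\,,\qquad \sigma:=\frac{\eps}{n}\,,\qquad K:=\frac{R^2}{\sigma^2}\,,\qquad N:=nK\,.
\end{equation}
Here $K$ is an integer. Since $\theta\le\eps\le1/10$, we have
\begin{equation}\label{eq:theta}
 (1-\theta)^{-m}\le e^{2\eps n}\qquad\text{and}\qquad m\theta^2\ln(1/\theta)\le\eps n\,.
\end{equation}
We write $\N=\{0,1,\dots\}$ and $x_-=\max(-x,0)$.

\paragraph{Gaussian regularisation.} Weighting each $x\in P$ by $\exp(-|x|^2/2R^2)$ changes the free entropy by at most $1/2$. Let $g=(g_1,\dots,g_K)\in\R^N$ consist of independent standard Gaussian vectors of $\R^n$, and let $\gamma$ be its law. Expectations $\E$ and norms $\|\cdot\|_p$ refer to $\gamma$ unless stated otherwise. The regularised partition function equals
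\[
 (2\pi R^2)^{n/2}\,\mathbb P\Big(\sigma\sum_{k=1}^K g_k\in P\Big)\,.
\]
We will measure this probability by the energy needed to steer the sum into $P$. A \emph{control} is a square-integrable map $v=(v_1,\dots,v_K):\R^N\to\R^N$ such that $v_k\in\R^n$ depends only on $g_1,\dots,g_k$. Its value is
\[
 \mathcal F(v):=\frac n2\ln(2\pi R^2)-\frac12\,\E|v|^2\,.
\]
A map $z:\R^N\to\R^d$ is a \emph{lift} of $v$ if, for some constant $c\in\R^n$,
\begin{equation}\label{eq:lift}
 \pi(z)=c+\sigma\sum_{k=1}^K(g_k+v_k)\,.
\end{equation}

\paragraph{The low-degree program.} A non-constant polynomial map cannot stay in $Q$. We only ask its slacks to be close to sums of squares.

\begin{definition}[Admissible control]
Let $D\ge1$ be an integer. A control $v$ is \emph{$D$-admissible} if it is a polynomial map of degree at most $D$ and has a polynomial lift $z$ of degree at most $D$ such that
\begin{equation}\label{eq:sos}
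 \|s_i(z)-q_i\|_2\le\eta\,\E s_i(z)\qquad\text{for all }i\in[m]\,,
\end{equation}
where each $q_i$ is a sum of squares of polynomials of degree at most $D$. We denote by $F_D$ the supremum of $\mathcal F(v)$ over $D$-admissible controls.
\end{definition}

The conditions \eqref{eq:lift} and \eqref{eq:sos} are convex in $(c,v,z,q)$, and $\mathcal F$ is concave.

\subsection{Main results}

The first result states that the program finds the free entropy at a degree that depends on the polytope only through the ratio $m/n$.

\begin{theorem}[Low-degree formula for the free entropy]\label{thm:formula}
There is an absolute constant $C_0$ such that, for every instance in standard form and every integer $D\ge C_0\,\eps^{-3/2}\ln^6(1/\theta)$,
\[
 \ln\vol P-7\eps n\le F_D\le\ln\vol P+10\eps n\,.
\]
\end{theorem}

Solving the program gives the main theorem. It does not assume standard form.

\begin{theorem}[Deterministic approximation of the volume radius]\label{thm:main}
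There is a deterministic algorithm which, given $P=\pi(Q)$ as above and a rational $\eps\in(0,1/2]$, outputs a rational number $V$ with
\[
 V\le\vol P\le(1+\eps)^n\,V\,.
\]
If the bits of $\eps$ are counted in $L$, its running time is
\begin{equation}\label{eq:time}
 L^{O(1)}\,(n/\eps)^{O\left(\eps^{-3/2}\ln^6(m/\eps n)\right)}\,.
\end{equation}
\end{theorem}

For fixed $\eps$, the bound \eqref{eq:time} is polynomial when $m=O(n)$ and is always quasi-polynomial in $L$.

\paragraph{Remark concerning smaller errors.} The accuracy may depend on $n$. If $m$ and $L$ are polynomial in $n$ and $0<\delta<2/3$, the choice $\eps\approx n^{-\delta}$ gives the factor $\exp(n^{1-\delta})$ in time $\exp(O(n^{3\delta/2}\ln^7n))$. Both are then subexponential.

\medskip
Because projections are allowed, other common descriptions are covered.

\begin{corollary}[Convex hulls and zonotopes]\label{cor:hull}
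The conclusion of Theorem~\ref{thm:main} holds for the convex hull of $m>n$ rational points of $\R^n$, and for the Minkowski sum of $m\ge n$ rational segments.
\end{corollary}

\begin{corollary}[Linear extensions]\label{cor:linext}
The number of linear extensions of a poset with $n$ elements and $m'$ cover relations can be approximated deterministically within $(1+\eps)^n$ in time \eqref{eq:time}, with $m=m'+2n$.
\end{corollary}

The last consequence concerns log-concave Gibbs measures on the cube.

\begin{corollary}[Free entropy of concave Hamiltonians]\label{cor:gibbs}
Let $\mathcal H(x)=\sum_{a}\min_{j}\ell_{a,j}(x)$, where the $\ell_{a,j}$ are $m'$ rational affine functions on $\R^n$. Then $\ln\int_{[-1,1]^n}e^{\mathcal H(x)}dx$ can be computed deterministically up to an additive error $\eps n$ in time \eqref{eq:time}, with $m=m'+2n+1$.
\end{corollary}

\section{Intermediate results for the perturbed model}\label{sec:intermediate}

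A transport inequality provides a control of nearly optimal value with a lift that stays in $Q$. This lift is only measurable. We perturb the model in two ways to make it regular, each at a cost $O(\eps n)$ in free entropy. In this section the instance is in standard form.

\paragraph{Localisation of the slacks.} The first perturbation restricts the measure to a set on which no slack varies too much.

\begin{lemma}[Slacks of bounded ratio]\label{lem:flat}
There are a Borel set $S\subseteq P$ with $\vol S\ge e^{-5\eps n}\vol P$, a Borel map $\chi:S\to Q$ with $\pi(\chi(x))=x$, and numbers $\kappa_i>0$ such that
\[
 1\le s_i(\chi(x))/\kappa_i\le 2/\eta\qquad\text{for all }x\in S\text{ and }i\in[m]\,.
\]
\end{lemma}

\paragraph{Replica perturbation.} Given $g$ and $t>0$, consider replicas $e^{-t}g+\sqrt{1-e^{-2t}}\,\xi$, with $\xi$ drawn independently from $\gamma$. The average over replicas is the Ornstein--Uhlenbeck operator
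\[
 T_tf(g):=\E_\xi\, f\big(e^{-t}g+\sqrt{1-e^{-2t}}\,\xi\big)\,.
\]
The second perturbation replaces a lift $z$ by $T_\eps z$. By convexity the new map still takes values in $Q$. The Gaussian term in \eqref{eq:lift} shrinks by $e^{-\eps}$, which costs $\eps n$.

\paragraph{Intermediate results.} Let $\Pi_D$ be the orthogonal projection of $L^2(\gamma)$ onto the polynomials of degree at most $D$. The gain from the perturbations is the following estimate, in which the number $N$ of variables plays no role.

\begin{proposition}[Concentration on low-degree squares]\label{prop:square}
There is an absolute constant $C_1$ with the following property. Let $t,\eta\in(0,1]$ and $M\ge3$, and let $s:\R^N\to[1,M]$ be measurable. For every integer $D\ge C_1t^{-3/2}\ln^6(M/\eta)$ there is a polynomial $r$ of degree at most $D$ with
\[
 \|\Pi_DT_ts-r^2\|_2\le\eta\,.
\]
\end{proposition}

\begin{proposition}[Cost of the perturbation]\label{prop:lower}
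There is an absolute constant $C_0$ such that, if $D\ge C_0\,\eps^{-3/2}\ln^6(1/\theta)$, some $D$-admissible control satisfies $\mathcal F(v)\ge\ln\vol P-7\eps n$.
\end{proposition}

When $m=O(n)$ the tolerance $\eta$ is a constant, so a lift satisfying \eqref{eq:sos} may typically violate a positive fraction of the constraints. The next result removes these violations and returns to the original polytope.

\begin{proposition}[Removal of the violations]\label{prop:upper}
Let $v$ be a control with an integrable lift $z$ such that $\E s_i(z)>0$ and $\E[s_i(z)_-]\le\eta\,\E s_i(z)$ for all $i\in[m]$. Then $\mathcal F(v)\le\ln\vol P+10\eps n$.
\end{proposition}

The perturbations are used only in the analysis. The algorithm never constructs $S$ or $\chi$.

\section{Technical background}\label{sec:background}

\subsection{Log-concavity and transport}

We use the Brunn--Minkowski inequality \cite{Schneider} in the following form. For convex bodies $A,A'\subset\R^n$ and $\lambda\in[0,1]$,
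\begin{equation}\label{eq:BM}
 \vol(\lambda A+(1-\lambda)A')\ge(\vol A)^{\lambda}(\vol A')^{1-\lambda}\,.
\end{equation}
We also need Talagrand's inequality, for the coupling that is constructed in its original proof.

\begin{theorem}[Talagrand's inequality, triangular form \cite{Talagrand}]\label{thm:talagrand}
Let $\nu$ be a probability measure on $\R^N$ with finite relative entropy $\mathrm{KL}(\nu\,|\,\gamma)$. There is a Borel map $\Xi:\R^N\to\R^N$, whose $j$-th coordinate depends only on the first $j$ variables, such that $\Xi(g)$ has law $\nu$ and
\[
 \tfrac12\,\E|\Xi(g)-g|^2\le\mathrm{KL}(\nu\,|\,\gamma)\,.
\]
\end{theorem}

In dimension one, $\Xi$ is the monotone rearrangement. In general one applies the one-dimensional case to the successive conditional laws of $\nu$, and sums using the chain rule for relative entropy.

\subsection{Gaussian analysis}

The facts in this subsection can be found in \cite{Janson,OD}. Every $f\in L^2(\gamma)$ has an orthogonal Hermite expansion $f=\sum_{j\ge0}f^{(j)}$, and
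\[
 T_tf=\sum_je^{-tj}f^{(j)}\,,\qquad \Pi_Df=\sum_{j\le D}f^{(j)}\,.
\]
If $f$ depends on only some of the variables, so do all the $f^{(j)}$. The operator $T_t$ contracts every $L^p(\gamma)$, and polynomials are dense in $L^4(\gamma)$. On polynomials $T_t=e^{-t\mathcal L}$, where $\E[f_1\,\mathcal Lf_2]=\E\sum_a\partial_af_1\,\partial_af_2$. Nelson's hypercontractive inequality gives
\begin{equation}\label{eq:hyper}
 \|f^{(j)}\|_4\le3^{j/2}\|f\|_2\qquad\text{and}\qquad\|f^{(j)}\|_2\le(q-1)^{-j/2}\|f\|_q\quad(1<q\le2)\,.
\end{equation}

Write $|\nabla^jf|$ for the Euclidean norm of the array of all $N^j$ partial derivatives of order $j$. For bounded measurable $f$, the function $y\mapsto\E f(g+y)$ is smooth, and
\begin{equation}\label{eq:shift}
 \big|\nabla_y^j\,\E f(g+y)\big|_{y=0}=\sqrt{j!}\;\|f^{(j)}\|_2\,.
\end{equation}
If $f$ is smooth and bounded, with bounded derivatives, then
\[
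 \E|\nabla^pf|^2=\sum_jj(j-1)\cdots(j-p+1)\|f^{(j)}\|_2^2\,.
\]
For $p=1$ this gives $\mathrm{Var} f\le\E|\nabla f|^2$, the Gaussian case of the Brascamp--Lieb inequality \cite{BL}. For general $p$ it gives the iterated form
\begin{equation}\label{eq:BL}
 \|f-\Pi_Jf\|_2^2\le(2/J)^p\;\E|\nabla^pf|^2\qquad\text{for integers }J\ge2p\,.
\end{equation}

\subsection{The ellipsoid method}

Besides linear programming, we use two consequences of the ellipsoid method \cite[Sections 4.3 and 4.6]{GLS}. Both algorithms are deterministic.

\begin{theorem}[Rounding and convex minimisation]\label{thm:GLS}
\leavevmode
\begin{enumerate}
\item[(a)] If $P=\pi(Q)$ has non-empty interior, one can find in time $L^{O(1)}$ an invertible rational affine map sending $P$ to a body between $B$ and $4n^2B$.
\item[(b)] Let a convex body be given by a polynomial-time membership test, a rational ball that it contains and a rational ball that contains it. The minimum over this body of a rational convex quadratic function can be computed up to an additive error $1/2$, in time polynomial in the dimension and in the bit length of these data.
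\end{enumerate}
\end{theorem}

In (a), separation for $P$ is a linear program. The ratio of radii obtained in \cite{GLS} is $(n+1)\sqrt n$, which leaves room for making the map rational.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of concentration on low-degree squares [Proposition~\ref{prop:square}]}

To control a square in $L^2$ we must approximate its root in $L^4$. The projections $\Pi_D$ are not uniformly bounded on $L^4$, so we use the following substitute.

\begin{lemma}[Polynomial approximation in $L^4$]\label{lem:jackson}
For $F\in L^4(\gamma)$, $u\in(0,1]$ and an integer $D\ge1$, there is a polynomial $r$ of degree at most $D$ with
\[
 \|T_uF-r\|_4\le\exp(-Du^{3/2}/8)\,\|F\|_4\,.
\]
\end{lemma}

\begin{proof}
The distance to a finite-dimensional subspace is attained and is continuous. By density and scaling, we may therefore assume that $F$ is a polynomial with $\|F\|_4=1$. Then $T_wF$ is defined for all complex $w$.

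We first check that $\|T_wF\|_4\le1$ when $|\arg w|\le\pi/3$; this is a special case of \cite{LP}. Put $w=\tau e^{\mathrm i\phi}$ with $|\phi|\le\pi/3$, and $f=T_wF$. Then
\[
 \frac{d}{d\tau}\E|f|^4=-4\re\Big(e^{\mathrm i\phi}\,\E\big[f\bar f^2\,\mathcal Lf\big]\Big)
 =-4\re\Big(e^{\mathrm i\phi}\,\E\Big[2|f|^2|\nabla f|^2+\bar f^2\sum_a(\partial_af)^2\Big]\Big)\,.
\]
This is at most $-4(2\cos\phi-1)\,\E[|f|^2|\nabla f|^2]\le0$, which proves the claim.

Let $G$ satisfy $\|G\|_{4/3}\le1$ and be orthogonal to all polynomials of degree at most $D$. By the Hahn--Banach theorem, it suffices to bound, at $w=u$, the entire function
\[
 \varphi(w):=\E[G\,T_wF]=\sum_{j>D}e^{-jw}\,\E[GF^{(j)}]\,.
\]
Consider the triangle $\{|\arg w|\le\pi/3,\ \re w\le2\}$. On its two slanted sides, $|\varphi|\le1$ and $\re w^{3/2}=0$. On its vertical side, $|w|^{3/2}\le8$, and \eqref{eq:hyper} gives
\[
 |\varphi(w)|\le\sum_{j>D}(\sqrt3\,e^{-2})^j\le\sum_{j>D}4^{-j}\le e^{-D}\,.
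\]
Thus $\varphi(w)\exp(Dw^{3/2}/8)$ has modulus at most one on the boundary. It is continuous on the triangle and holomorphic inside, so the maximum principle gives $|\varphi(u)|\le\exp(-Du^{3/2}/8)$.
\end{proof}

The next lemma shows that the derivatives of the square root depend on $M$ only through its logarithm.

\begin{lemma}[Derivatives of the square root]\label{lem:root}
Let $s,t,M$ be as in Proposition~\ref{prop:square}, and set $h:=\sqrt{T_ts}$ and $\lambda:=\sqrt{(\ln M)/t}$. Then, at every point and for every $j\ge1$,
\[
 |\nabla^jh|\le j!\,(4\lambda)^j\,h\,.
\]
\end{lemma}

\begin{proof}
Let $f:=T_ts$, fix a point $g$, and put $\tilde s(\xi):=s(e^{-t}g+\sqrt{1-e^{-2t}}\,\xi)$. Then $f(g+y)=\E_\xi\,\tilde s(\xi+\mu y)$, where $\mu^2=1/(e^{2t}-1)\le1/t$. Take $q=1+1/\ln M$. Since $1\le\tilde s\le M$, we have $\E_\xi\tilde s^{\,q}\le ef(g)$ and $ef(g)\ge1$. Hence $\|\tilde s\|_q\le ef(g)$. By \eqref{eq:shift} and \eqref{eq:hyper},
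\[
 |\nabla^jf|\le\mu^j\sqrt{j!}\,(\ln M)^{j/2}\,ef\le e\,j!\,\lambda^jf\,.
\]

Now differentiate the identity $h^2=f$ a total of $j$ times. The Euclidean norm of a tensor product is the product of the norms, so
\[
 2h\,|\nabla^jh|\le|\nabla^jf|+\sum_{l=1}^{j-1}\binom jl|\nabla^lh|\,|\nabla^{j-l}h|\,.
\]
In terms of $\beta_j:=|\nabla^jh|/(j!\,(4\lambda)^jh)$, this yields $2\beta_j\le e\,4^{-j}+\sum_{l=1}^{j-1}\beta_l\beta_{j-l}$. The partial sums $\Sigma_j:=\beta_1+\dots+\beta_j$, with $\Sigma_0=0$, therefore satisfy $2\Sigma_j\le e/3+\Sigma_{j-1}^2$. By induction $\Sigma_j\le1$, and in particular $\beta_j\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
Keep the notation of Lemma~\ref{lem:root}, and note that $1\le h\le\sqrt M$ and $\lambda\ge1$. Set
\[
 p:=\lceil\log_2(16M/\eta)\rceil\,,\qquad J:=\lceil2^{11}\lambda^2p^2\rceil\,,\qquad u:=\frac1{8J}\,.
\]
We have $pu^{-3/2}=O(t^{-3/2}\ln^{11/2}(M/\eta))$. A large enough $C_1$ thus ensures $D\ge12pu^{-3/2}$, and then also $tD\ge p$.

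By \eqref{eq:BL}, Lemma~\ref{lem:root} and $p!\le p^p$,
\[
 \|h-\Pi_Jh\|_2^2\le M\,(32\lambda^2p^2/J)^p\le64^{-p}M\,.
\]
Let $h_0:=(I-T_u)^ph$. The operator $(I-T_u)^p$ multiplies $h^{(j)}$ by $(1-e^{-uj})^p$. This factor is at most $8^{-p}$ for $j\le J$, and at most one for all $j$. Hence $\|h_0\|_2\le2\cdot8^{-p}\sqrt M$. Also $\|h_0\|_\infty\le2^p\sqrt M$, so
\[
 \|h_0\|_4\le\big(\|h_0\|_2\,\|h_0\|_\infty\big)^{1/2}\le2^{-p}\sqrt{2M}\,.
\]

Expanding the power gives $h-h_0=T_uF$, where
\[
 F:=\sum_{l=1}^p(-1)^{l-1}\binom pl\,T_{(l-1)u}h\,,\qquad\|F\|_\infty\le2^p\sqrt M\,.
\]
Lemma~\ref{lem:jackson} provides a polynomial $r$ of degree at most $D$ with
\[
 \|T_uF-r\|_4\le e^{-3p/2}\,2^p\sqrt M\le2^{-p}\sqrt M\,.
\]
It follows that $\|h-r\|_4\le3\cdot2^{-p}\sqrt M$ and $\|h+r\|_4\le5\sqrt M$. By the Cauchy--Schwarz inequality,
\[
 \|T_ts-r^2\|_2\le\|h-r\|_4\,\|h+r\|_4\le15\cdot2^{-p}M\,.
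\]
Finally, $\|T_ts-\Pi_DT_ts\|_2\le e^{-tD}M\le2^{-p}M$. The total error is at most $16\cdot2^{-p}M\le\eta$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:flat} and Proposition~\ref{prop:lower}}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
For $x\in P$, let $\chi_0(x)$ be the point of least norm in $Q\cap\pi^{-1}(x)$. This is a Borel map. Let $X$ be uniform on $P$; in this proof, expectations are over $X$. Let $z_0$ be the midpoint between $\E\chi_0(X)$ and an interior point of $Q$. Then $s_i(z_0)>0$ and $\E s_i(\chi_0(X))\le2s_i(z_0)$. Put
\[
 \chi_1:=(1-\eps)\chi_0+\eps z_0\,,\qquad y_i(x):=\frac{s_i(\chi_1(x))}{s_i(z_0)}\,,\qquad j_i(x):=\big\lfloor\theta^2y_i(x)/2\big\rfloor\,.
\]
We have $y_i\ge\eps$ and $\E y_i(X)\le2$, so $\E j_i(X)\le\theta^2$.

The Shannon entropy of the vector $j(X)\in\N^m$ is at most its cross-entropy with respect to the law $\prod_i(1-\theta)\theta^{j_i}$. By \eqref{eq:theta}, this is at most
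\[
 -m\ln(1-\theta)+m\theta^2\ln(1/\theta)\le3\eps n\,.
\]
Some value of $j(X)$ therefore has probability at least $e^{-3\eps n}$. Let $S_0\subseteq P$ be the set on which that value is taken.

On $S_0$, the function $y_i$ lies in $[\eps,2/\theta^2]$ if $j_i=0$, and in $[2j_i/\theta^2,2(j_i+1)/\theta^2]$ otherwise. In both cases the endpoints have ratio at most $2/\eta$. Let $S$ be the image of $S_0$ under the homothety
\[
 x\mapsto\pi(\chi_1(x))=(1-\eps)x+\eps\pi(z_0)\,,
\]
and let $\chi$ be $\chi_1$ composed with the inverse homothety. Take for $\kappa_i$ the left endpoint of the interval above, multiplied by $s_i(z_0)$. The volume bound follows from $(1-\eps)^n\ge e^{-2\eps n}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Take $S,\chi,\kappa_i$ from Lemma~\ref{lem:flat}. Let $\nu$ be $\gamma$ conditioned on the event $\{e^\eps\sigma\sum_kg_k\in S\}$. Under $\gamma$, the vector $e^\eps\sigma\sum_kg_k$ is centred Gaussian with covariance $e^{2\eps}R^2I$. On $S\subseteq RB$ its density is at least $(2\pi R^2)^{-n/2}e^{-\eps n-1/2}$. The relative entropy of $\nu$ is minus the logarithm of the probability of the event. Using $\eps n\ge1$, we get
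\[
 \mathrm{KL}(\nu\,|\,\gamma)\le\frac n2\ln(2\pi R^2)-\ln\vol P+7\eps n\,.
\]

Apply Theorem~\ref{thm:talagrand}, listing the coordinates of $g_1$ first, then those of $g_2$, and so on. Then $v^*:=\Xi(g)-g$ is a control with $\mathcal F(v^*)\ge\ln\vol P-7\eps n$. Moreover,
\[
 x^*:=e^\eps\sigma\sum_k(g_k+v_k^*)
\]
lies in $S$ almost surely. Put $z^*:=\chi(x^*)$ and define
\[
 z:=\Pi_DT_\eps z^*\,,\qquad v:=e^\eps\,\Pi_DT_\eps(v^*-\E v^*)\,.
\]
These are polynomial maps of degree at most $D$, and $v$ is a control. On centred functions $T_\eps$ has $L^2$ norm $e^{-\eps}$. Hence $\E|v|^2\le\E|v^*|^2$, that is, $\mathcal F(v)\ge\mathcal F(v^*)$. Since $T_\eps g_k=e^{-\eps}g_k$,
\[
 \pi(z)=\Pi_DT_\eps x^*=e^\eps\sigma\sum_k\E v_k^*+\sigma\sum_k(g_k+v_k)\,,
\]
so $z$ is a lift of $v$.

It remains to check \eqref{eq:sos}. As $s_i$ is affine, $s_i(z)=\Pi_DT_\eps[s_i(z^*)]$. The function $s_i(z^*)/\kappa_i$ takes values in $[1,M]$ with $M=2/\eta$, and $M/\eta\le2\theta^{-6}\le\theta^{-7}$. With $C_0:=7^6C_1$, Proposition~\ref{prop:square} applies at $t=\eps$. It gives polynomials $r_i$ of degree at most $D$ such that
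\[
 \|s_i(z)-\kappa_ir_i^2\|_2\le\eta\,\kappa_i\le\eta\,\E s_i(z^*)=\eta\,\E s_i(z)\,.
\]
Thus $v$ is $D$-admissible.
\end{proof}

\subsection{Proof of the removal of the violations [Proposition~\ref{prop:upper}]}

We first bound the volume gained by moving the facets. Let $\bar z:=\E z$ and $\bar s_i:=s_i(\bar z)=\E s_i(z)>0$. For $u\in(0,\infty)^m$, define
\[
 Q(u):=\{z'\in\R^d:(a_i,z'-\bar z)\le u_i\bar s_i\ \ \forall i\}=\{z'\in\R^d:s_i(z')\ge(1-u_i)\bar s_i\ \ \forall i\}\,.
\]
This polyhedron has $\bar z$ in its interior. It is bounded because it has the same recession cone as $Q=Q(\mathbf 1)$. The function $\Psi(u):=\ln\vol\pi(Q(u))$ is thus finite. It is non-decreasing in each variable, and concave by \eqref{eq:BM}.

Let $\omega$ be a supergradient of $\Psi$ at $\mathbf 1$. Monotonicity gives $\omega_i\ge0$. Since $Q(\tau\mathbf 1)$ is a dilate of $Q$, we have $n\ln\tau\le(\tau-1)\sum_i\omega_i$ for every $\tau>0$. This forces
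\[
 \sum_{i=1}^m\omega_i=n\,.
\]
For $j\in\N^m$, let $P_j:=\pi(Q(u))$ with $u_i=1+\eps(j_i+1)$. Then $P_j\supseteq P\supseteq B$, and
\begin{equation}\label{eq:tangent}
 \vol P_j\le\exp\Big(\eps n+\eps\sum_i\omega_ij_i\Big)\vol P\,.
\end{equation}

Next define a penalty on $\R^n$ by
\[
 \psi(y):=\min\Big\{2l+\sum_i\big(\ln(1/\theta)+\eps\omega_i\big)j_i\ :\ l\in\N,\ j\in\N^m,\ y\in(1+l/n)P_j\Big\}\,.
\]
It is finite, non-negative and Borel. Summing over all pairs $(l,j)$, and using \eqref{eq:tangent}, $(1+l/n)^n\le e^l$ and \eqref{eq:theta}, we obtain
\begin{equation}\label{eq:psiint}
 \int e^{-\psi(y)}\,dy\le e^{\eps n}\vol P\,\sum_{l\in\N}e^{-l}\sum_{j\in\N^m}\theta^{\sum_ij_i}\le e^{4\eps n}\vol P\,.
\end{equation}

Let $g_{K+1}$ be one more independent standard Gaussian vector of $\R^n$; expectations now include it. Set $v_0:=0$ and
\[
 Y:=\pi(z)+\sigma g_{K+1}=c+\sigma\sum_{k=1}^{K+1}(g_k+v_{k-1})\,.
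\]
Choose $j_i:=\lfloor s_i(z)_-/(\eps\bar s_i)\rfloor$ and $l:=\lceil\eps|g_{K+1}|\rceil$. Then $\pi(z)\in P_j$, and $\sigma g_{K+1}\in(l/n)B\subseteq(l/n)P_j$. By convexity, $Y\in(1+l/n)P_j$. The hypothesis gives $\E j_i\le\eta/\eps=\theta^2$, and $\E l\le1+\eps\sqrt n\le2\eps n$. Hence, by \eqref{eq:theta},
\begin{equation}\label{eq:psimean}
 \E\psi(Y)\le4\eps n+m\theta^2\ln(1/\theta)+\eps n\theta^2\le6\eps n\,.
\end{equation}

Because $v_{k-1}$ depends only on $g_1,\dots,g_{k-1}$, the map $(g_k)_{k\le K+1}\mapsto(g_k+v_{k-1})_{k\le K+1}$ preserves Lebesgue measure. For the same reason $\E(g_k,v_{k-1})=0$. A change of variables and Jensen's inequality give
\begin{align*}
 \E\exp\Big(-\psi\Big(c+\sigma\sum_{k=1}^{K+1}g_k\Big)\Big)
 &=\E\exp\Big(-\psi(Y)-\sum_{k=1}^{K+1}(g_k,v_{k-1})-\frac12|v|^2\Big)\\
 &\ge\exp\Big(-\E\psi(Y)-\frac12\E|v|^2\Big)\,.
\end{align*}
The Gaussian vector on the left has covariance $(K+1)\sigma^2I$, so its density is at most $(2\pi R^2)^{-n/2}$. The left-hand side is therefore at most $(2\pi R^2)^{-n/2}\int e^{-\psi}$. Taking logarithms and inserting \eqref{eq:psiint} and \eqref{eq:psimean} yields $\mathcal F(v)\le\ln\vol P+10\eps n$. \qed

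\subsection{Proof of the results for the original polytope [Theorems~\ref{thm:formula} and~\ref{thm:main}]}\label{sec:proofmain}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
The lower bound is Proposition~\ref{prop:lower}. For the upper bound, let $v$ be admissible, with associated $z$ and $q$. Since $q_i\ge0$, we have $s_i(z)_-\le|s_i(z)-q_i|$. Condition \eqref{eq:sos} then gives $\E[s_i(z)_-]\le\eta\,\E s_i(z)$, and in particular $\E s_i(z)\ge0$. If all these means are positive, Proposition~\ref{prop:upper} applies.

Otherwise, let $z_0$ be an interior point of $Q$. The triple
\begin{equation}\label{eq:trivial}
 v=-g\,,\qquad z\equiv z_0\,,\qquad q_i\equiv s_i(z_0)
\end{equation}
is admissible and has positive means. Apply Proposition~\ref{prop:upper} to a convex combination of the two triples, and let the weight of \eqref{eq:trivial} tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
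Write $\eps_0$ for the requested accuracy and put $\eps:=1/\lceil50/\eps_0\rceil$. It suffices to compute a rational $\hat F$ with $|\hat F-\ln\vol P|\le11\eps n$. Indeed, any rational $V$ between $e^{\hat F-12\eps n}$ and $e^{\hat F-11\eps n}$ is then a valid output, because $e^{23\eps}\le e^{\eps_0/2}\le1+\eps_0$.

\emph{Reduction to standard form.} Linear programming finds the affine hull of $Q$. If this hull does not project onto $\R^n$, we output $V=0$. Otherwise we parametrise it by the first $n$ coordinates and some of the others, and discard the slacks that become constant. Now $Q$ has non-empty interior and $m$ has not increased.

If $\eps n<1$, we replace $P$ by the product of $1/\eps$ copies of itself. This preserves $m/n$ and $n^{-1}\ln\vol P$. Finally we apply Theorem~\ref{thm:GLS}(a), which multiplies the volume by a known determinant. The instance is now in standard form. Choose an integer $D$ that satisfies the bound in Theorem~\ref{thm:formula} and exceeds it by at most a constant factor. As $\eps n\ge1$, it remains to compute $F_D$ up to an error $3/4$.

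\emph{The convex body.} Let $\mathbf h$ be the vector of monic Hermite polynomials in $N$ variables of degree at most $D$, with first entry $1$. The sums of squares in \eqref{eq:sos} are exactly the polynomials $q_i=\mathbf h^\top G_i\mathbf h$ with $G_i$ positive semi-definite. We take as variables the vector $c$, the allowed Hermite coefficients of $v$, the Hermite coefficients of the last $d-n$ components of $z$, and the symmetric matrices $G_i$. The first $n$ components of $z$ are then defined by \eqref{eq:lift}. We impose $G_i\succeq0$, the inequalities \eqref{eq:sos}, and $\E|v|^2\le2N$. The last constraint does not change the optimum, because \eqref{eq:trivial} has $\E|v|^2=N$.

Below, $W$ denotes quantities bounded by a fixed polynomial in $L$ and $(N+1)^D$. There are at most $W$ variables, and all coefficients are rationals with at most $W$ bits. The feasible set is closed and convex. Membership can be tested exactly in time $W$, by checking the sign of the right-hand side of \eqref{eq:sos} and squaring.

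\emph{Inner and outer balls.} Linear programming gives a rational $z_0$ with all $s_i(z_0)\ge2^{-W}$. In \eqref{eq:trivial}, replace $q_i$ by the polynomial with Gram matrix $G_i=s_i(z_0)e_1e_1^\top+\delta I$. For a small enough $\delta=2^{-W}$, every constraint holds with a margin $2^{-W}$. A ball of radius $2^{-W}$ around this point is therefore feasible.

Conversely, every feasible point has $\E z\in Q$. The entries of $\mathbf h$ are orthogonal and have norm at least one, so
\[
 \operatorname{tr}G_i\le\E q_i\le2s_i(\E z)\le2^W\,.
\]
This bounds $G_i$, hence $q_i$, and by \eqref{eq:sos} also the coefficients of $s_i(z)$. The $a_i$ span $\R^d$, so the coefficients of $z$ are at most $2^W$. Those of $v$ are bounded by the energy constraint, and $c$ is then bounded by \eqref{eq:lift}.

Theorem~\ref{thm:GLS}(b) now computes the minimum of $\frac12\E|v|^2$ up to $1/2$ in time $W$. The logarithms of $2\pi R^2$ and of the determinant can be computed to the remaining accuracy. Since $N$ is polynomial in $n/\eps$, the total time is \eqref{eq:time}.
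\end{proof}

\subsection{Proof of Corollaries~\ref{cor:hull}, \ref{cor:linext} and~\ref{cor:gibbs}}

\begin{proof}[Proof of Corollaries~\ref{cor:hull} and~\ref{cor:linext}]
The convex hull of $m$ points is an affine image of a simplex with $m$ facets. A sum of $m$ segments is an affine image of a cube with $2m$ facets. If the affine map is not onto $\R^n$, the volume is zero. Otherwise a rational change of coordinates turns the map into $\pi$, and Theorem~\ref{thm:main} applies.

The order polytope of a poset is the set of $x\in[0,1]^n$ with $x_a\le x_b$ whenever $b$ covers $a$. It is defined by $m'+2n$ inequalities. The number of linear extensions is $n!$ times its volume \cite{Stanley}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gibbs}]
Taking independent copies of the system preserves the free entropy per variable and does not increase $m/n$. We may thus assume $n\ge16/\eps^2$, so that $\ln(2en)\le2\sqrt n\le\eps n/2$. Compute the maximum $\mathcal H_*$ of $\mathcal H$ on the cube by linear programming. For $r>0$, let $f(r)$ be the volume of $\{x\in[-1,1]^n:\mathcal H(x)\ge\mathcal H_*-r\}$. This set is the projection of the bounded polytope
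\[
 \Big\{(x,y):x\in[-1,1]^n,\ \ y_a\le\ell_{a,j}(x)\ \ \forall a,j,\ \ \sum_ay_a\ge\mathcal H_*-r\Big\}\,,
\]
which is defined by $m'+2n+1$ inequalities.

The partition function equals $e^{\mathcal H_*}I$, where $I:=\int_0^\infty e^{-r}f(r)\,dr$. Let $I_*$ be the largest of the numbers $e^{-r}f(r)$ for $r=1,\dots,n$. Since $f$ is non-decreasing, $I\ge I_*$, and the integral over $[0,n]$ is at most $enI_*$. Concavity of $\mathcal H$ gives $f(r)\le(r/n)^nf(n)$ for $r\ge n$. The integral over $[n,\infty)$ is therefore at most $f(n)\,n!/n^n\le enI_*$. We conclude that
\[
 0\le\ln I-\ln I_*\le\ln(2en)\le\eps n/2\,.
\]
It remains to apply Theorem~\ref{thm:main}, with accuracy $\eps/4$, to $f(1),\dots,f(n)$.
\end{proof}

\end{document}
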